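\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Nn}{\mathcal N}
\newcommand{\bD}{\boldsymbol\Delta}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}

\title[Bulk superconductivity in BCS theory]{Bulk superconductivity near the second critical field in BCS theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the onset of bulk superconductivity in the two-dimensional BCS model at weak coupling, outside the Ginzburg-Landau limit. On a fixed interval of temperatures below $T_c$, we prove that the phase boundary is the Helfand-Werthamer curve, that the transition is continuous, and that the triangular Abrikosov lattice gives the leading term of the free energy, among order parameters of arbitrary period. At every lower positive temperature the same holds among order parameters below a fixed amplitude.
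\end{abstract}
\maketitle

\section{Introduction}
We consider a two-dimensional gas of electrons with an attractive contact interaction, in a constant perpendicular magnetic field $B$. In the theory of Bardeen, Cooper and Schrieffer \cite{BCS}, the order parameter $\Delta:\R^2\to\mathbb C$ enters through the Bogoliubov-de Gennes operator
\begin{equation}\label{eq:H}
H_\Delta=\begin{pmatrix}h&\Delta\\ \bar\Delta&-\bar h\end{pmatrix},
\qquad h=\frac1{2k}\big(p_{{\bf F}/2}^2-k^2\big).
\end{equation}
Here $p_{\bf A}=-i\nabla+{\bf A}$, ${\bf F}=(-x_2/2,x_1/2)$, and the bar is complex conjugation. The unit of length is $\ell=(\hbar/2eB)^{1/2}$ and the unit of energy is $\hbar v_F/\ell$, where $v_F$ is the Fermi velocity. The parameter $k$ is the Fermi momentum, and $k\to\infty$ is the weak coupling limit. At temperature $T$, the free energy per unit area is formally
\begin{equation}\label{eq:formal}
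\frac1{\sf g}\langle|\Delta|^2\rangle-T\operatorname{Tr}\Big[\log\cosh\frac{H_\Delta}{2T}-\log\cosh\frac{H_0}{2T}\Big],
\end{equation}
where the bracket is a mean value and the trace is per unit area. As usual, we divide by the density of states $\nu=k/2\pi$ and eliminate the coupling ${\sf g}$ in favor of the critical temperature $T_c$ at zero field. This gives the functional $\F$ of Section~\ref{sec:2}.

Physicists expect the normal state $\Delta=0$ to give way to a triangular lattice of vortices \cite{A,KRA} when $B$ decreases through the second critical field $H_{C_2}$. In Ginzburg-Landau theory this transition is well understood \cite{SS,AS,FH}. With $b=H_{C_2}/B$, Fournais and Helffer \cite{FH} showed that the order parameter is $O(\sqrt{b-1})$ in the bulk. Their proof, like the energy asymptotics of \cite{AS}, reduces the problem to the lowest Landau band. That the triangular lattice is optimal in this band was recently deduced by Di Fratta and Slastikov \cite{DS}, and by Cheng \cite{Ch}, from the Gaussian minorants constructed in \cite{OAI}.

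Ginzburg-Landau theory, however, describes only one endpoint of the phase boundary: it arises from \eqref{eq:formal} when $T/T_c\to1$ and $B\to0$ \cite{G}. This limit was made rigorous, for a general class of interactions, in \cite{FHSS}. For a constant field, \cite{FHL} gives the slope of the critical curve at the endpoint by a linear analysis, and \cite{DHM} treats the nonlinear problem on a cell carrying a fixed flux. For the rest of the boundary, a formal linearization led Helfand and Werthamer \cite{HW} to the equation whose planar form is
\begin{equation}\label{eq:HW}
\log\frac{T_c}{T}=\lambda(T):=\int_0^\infty\frac{2\pi T}{\sinh(2\pi Tr)}\big(1-e^{-r^2/4}\big)\,dr .
\end{equation}
The function $\lambda$ decreases from $\infty$ to $0$. Since our units depend on $B$, \eqref{eq:HW} assigns one field to each reduced temperature $T/T_c\in(0,1)$. Below this field the nonlinearity is nonlocal on the scale of the vortex spacing \cite{E}, so the results on the Ginzburg-Landau functional do not apply. We know of no earlier proof of \eqref{eq:HW} for the nonlinear model, and of no rigorous result on the lattice that it selects.

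Our main result, Theorem~\ref{thm:main} below, treats both questions. There is a universal $t_*<1$ such that the following holds for $t_*\le T/T_c<1$. For large $k$, the normal state is the only minimizer on one side of a curve which converges to \eqref{eq:HW}. At a small distance $\delta$ on the other side,
\begin{equation}\label{eq:main}
\inf\F=-\frac{\delta^2}{2\gamma(T)}\,(1+o(1)),\qquad \gamma(T)=\sum_{w\in\Lambda}V_T(w),
\end{equation}
where $\Lambda$ is the triangular lattice of covolume $2\pi$. The infimum is over all periodic order parameters, with any number of vortices per cell. For $0<T/T_c<t_*$ the same is true among order parameters below a fixed amplitude, which does not depend on $k$, $\delta$ or the cell.

The interaction in \eqref{eq:main} is
\begin{equation}\label{eq:V}
V_T(w)=\mathbb E\int_{-1}^1\!\int_{-1}^1\exp\Big(-\frac{|w|^2}2\,\frac{1+\beta^2+Z}{1+\alpha^2+Z}\Big)\frac{d\alpha\,d\beta}{1+\alpha^2+Z},
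\end{equation}
where $Z=32T^2\sum_{j\ge1}j^{-2}Z_j$ and the $Z_j$ are independent exponential variables of mean one. This formula is the first new ingredient. It shows that the nonlocal interaction is a positive mixture of Gaussians \emph{at every temperature}, and this is why the triangular lattice is selected. The second ingredient is a convexity inequality which controls order parameters of arbitrary size, uniformly in $k$ and in the cell.

Let us finally comment on the scope of \eqref{eq:main}. As $T\to\infty$, that is $T/T_c\to1$ along \eqref{eq:HW}, one finds
\[
\gamma(T)\sim\frac{7\zeta(3)}{8\pi^2T^2}\sum_{w\in\Lambda}e^{-|w|^2/2},
\]
the product of Gor'kov's coefficient and Abrikosov's constant $1.1596\ldots$. Thus \eqref{eq:main} contains the Ginzburg-Landau answer as a limit. We do not compute $t_*$, and below $t_*$ we do not exclude a jump to a state of large amplitude. As in \cite{DHM}, the induced field and the Zeeman energy are not included. The optimality of $\Lambda$ uses the preprint \cite{OAI}, through the statement quoted in Section~\ref{sec:3}. The location and the continuity of the transition do not depend on it.

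\section{Uniform estimates on the BCS functional}\label{sec:2}
Write $x\wedge y=x_1y_2-x_2y_1$ and
\[
(S_yf)(x)=e^{\frac i2x\wedge y}f(x+y),\qquad (U_yf)(x)=e^{-\frac i2x\wedge y}f(x+y).
\]
The magnetic translations $U_y$ commute with $p_{\bf F}$ and with every $S_{y'}$, and
\begin{equation}\label{eq:weyl}
S_yS_{y'}=e^{\frac i2y\wedge y'}S_{y+y'},\qquad S_yU_{-y}=e^{ix\wedge y}.
\end{equation}
We call $\Delta$ \emph{periodic} if it is bounded and $U_y\Delta=c_y\Delta$, $|c_y|=1$, for all $y$ in a lattice $\Gamma$ with covolume in $2\pi\mathbb N$. Functions in the same formula share $\Gamma$ and the $c_y$, and no constant below depends on these data. We write $\langle\cdot\rangle$ for the mean over a cell $\Omega$ and $\|\Delta\|_p=\langle|\Delta|^p\rangle^{1/p}$.

Let $\Pi_n$ be the projection on the $n$th Landau band of $p_{\bf F}^2$, and let $\ell_n(y)=L_n(|y|^2/2)e^{-|y|^2/4}$, with $L_n$ the Laguerre polynomial. Recall that $|\ell_n|\le1$ and that, for radial integrable $\varphi$,
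\begin{equation}\label{eq:landau}
\int\varphi(y)S_y\,dy=\sum_n\Big(\int\varphi\,\ell_n\Big)\Pi_n,\qquad \Pi_0S_y\Pi_0=\ell_0(y)\Pi_0 .
\end{equation}
In particular $\Pi_n=(2\pi)^{-1}\int\ell_n(y)S_y\,dy$ is bounded on every $L^p$, with norm at most $2$ when $n=0$. We let $f_\triangle$ be the function in the lowest band with $\Gamma=\Lambda$ and $\|f_\triangle\|_2=1$, which is unique up to a phase and a translation.

The operator $H_\Delta$ commutes with the magnetic translations by $\Gamma$ of the electrons and holes. On the algebra of such operators we use the trace
\[
\tau(X)=(\nu|\Omega|)^{-1}\operatorname{Tr}(1_\Omega X1_\Omega)
\]
and the norms $\|X\|_p=\tau(|X|^p)^{1/p}$. H\"older's inequality and interpolation hold for these norms \cite{FK,PX}. We use the same notation for the blocks of $X$, and $\|X\|$ is the operator norm.

We say that $D$ \emph{has kernel} $d$ if $(Du)(x)=\int d(y)e^{\frac i4x\wedge y}u(x+y)\,dy$. Then $\|D\Delta\|_2^2=\nu^{-1}\|d\|_{L^2}^2\|\Delta\|_2^2$, so interpolation gives
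\begin{equation}\label{eq:KSS0}
\|D\Delta\|_p\le\|D\|^{1-2/p}\big(\nu^{-1}\|d\|_{L^2}^2\big)^{1/p}\|\Delta\|_p,\qquad 2\le p\le\infty .
\end{equation}
Throughout, $\omega$ runs over $\pi T,3\pi T,5\pi T,\dots$, and $kT\ge1$. The resolvent $G=(h-i\omega)^{-1}$ has a radial kernel $g_\omega$. The eigenvalues of $h$ are $\xi_n=(n+\frac12-k^2)/2k$, each with density $1/4\pi$. Hence
\[
\chi_k(\omega):=\nu^{-1}\|g_\omega\|_{L^2}^2=\frac1{2k}\sum_{n\ge0}\frac1{\xi_n^2+\omega^2}\le\frac C\omega .
\]
Put $\G=(H_0-i\omega)^{-1}=\operatorname{diag}(G,-\bar G)$, $\bD=H_\Delta-H_0$ and $X=\bD\G$. Bold letters will always denote the off-diagonal matrix associated in this way with a function. By \eqref{eq:KSS0},
\begin{equation}\label{eq:KSS}
\|\bD\G\|_p+\|\G\bD\|_p\le C\omega^{-1+1/p}\|\Delta\|_p,\qquad 2\le p\le\infty .
\end{equation}

With $\phi(t)=t-\log(1+t)\ge0$, we define the BCS functional by
\begin{equation}\label{eq:F}
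\begin{gathered}
\F(\Delta)=2T\sum_\omega E_\omega(\Delta)-\theta\|\Delta\|_2^2\in(-\infty,+\infty],\\
E_\omega(\Delta)=\tfrac12\tau\,\phi(X+X^*+X^*X).
\end{gathered}
\end{equation}
This is the renormalized form of \eqref{eq:formal}. Indeed, $|1+X|^2=\G^*(H_\Delta^2+\omega^2)\G$ and $X$ is off-diagonal, so the logarithm of the determinant of $|1+X|$ is $\chi_k(\omega)\|\Delta\|_2^2-E_\omega(\Delta)$. Since $\cosh(t/2T)=\prod_\omega(1+t^2/\omega^2)$, \eqref{eq:formal} becomes \eqref{eq:F} with $\theta=2T\sum_\omega\chi_k(\omega)-(\nu{\sf g})^{-1}$. The logarithmic divergence of this sum is absorbed in ${\sf g}$, which is fixed by the gap equation at zero field. The number $\chi_k(\omega)$ differs by at most $1/k\omega^2$ from its value at zero field. Therefore, for $T$ and $T_c$ in compact subsets of $(0,\infty)$,
\begin{align*}
\theta&=\int_{-k/2}^\infty\frac{\tanh(\xi/2T)-\tanh(\xi/2T_c)}{2\xi}\,d\xi+O(k^{-1})\\
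&=\log\frac{T_c}T+O(k^{-1}).
\end{align*}
We take $k$, $T$ and $\theta$ as the parameters. The precise version of \eqref{eq:main} is the following.

\begin{theorem}\label{thm:main}
There is a universal constant $T_*$ with the following property. For every compact interval $I\subset(0,\infty)$ there exist $k_0$ and $\eta\in(0,\infty]$, with
\[
\eta=\infty\quad\text{if}\quad I\subset[T_*,\infty),
\]
such that the statements below hold for $T\in I$ and $k\ge k_0$. In them, $\mathcal A$ is the set of all periodic $\Delta$, with arbitrary $\Gamma$, such that $\|\Delta\|_\infty\le\eta$.

{\rm(i)} There is $\theta_k(T)$, converging to $\lambda(T)$ uniformly on $I$ as $k\to\infty$, such that $\F>0$ on $\mathcal A\setminus\{0\}$ if $\theta\le\theta_k(T)$, and $\inf_{\mathcal A}\F<0$ if $\theta>\theta_k(T)$.

{\rm(ii)} Let $k\to\infty$ and $\delta:=\theta-\theta_k(T)\searrow0$, at any relative rate. Then, uniformly for $T\in I$,
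\[
\inf_{\mathcal A}\F=-\frac{\delta^2}{2\gamma(T)}+o(\delta^2)=\F\Big(\sqrt{\delta/\gamma(T)}\,f_\triangle\Big)+o(\delta^2).
\]

{\rm(iii)} In the same limit, suppose that $\Delta\in\mathcal A$ and $\F(\Delta)=\inf_{\mathcal A}\F+o(\delta^2)$. Then there is a periodic $u$ in the lowest Landau band with
\[
\|\Delta-u\|_2^2=o(\delta),\qquad\|u\|_2^2=\delta/\gamma(T)+o(\delta),
\]
whose radial diffraction pattern converges to that of $f_\triangle$. That is, if $\rho_q$ are the Fourier coefficients of $|u|^2/\|u\|_2^2$, then for every bounded continuous $\varphi$,
\[
\sum_q|\rho_q|^2\varphi(|q|)\to\sum_{w\in\Lambda}e^{-|w|^2/2}\varphi(|w|).
\]
\end{theorem}

The number $t_*$ of the Introduction is $e^{-\lambda(T_*)}$. Unless stated otherwise, constants may depend on $I$, but not on $k$.

In the proof we split $E_\omega=Q_\omega+\Nn_\omega$, where
\[
Q_\omega(\Delta)=\tfrac14\tau(X+X^*)^2=\chi_k(\omega)\|\Delta\|_2^2-\Rea\tau K,\qquad K=G\Delta\bar G\bar\Delta .
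\]
Let $R=(H_\Delta-i\omega)^{-1}$. Since $(1+X)^{-1}=1-\bD R$, the derivative of $E_\omega$ in a direction $a$ is $\Rea\tau((X^*+\bD R){\bf a}\G)$. That of $Q_\omega$ is $\Rea\tau((X^*+X){\bf a}\G)$. Using $\G\bD R=\G-R$, we get
\begin{equation}\label{eq:der}
\frac d{ds}\Nn_\omega(\Delta+sa)\Big|_{s=0}=-\Rea\tau\big({\bf a}(R-\G+\G\bD\G)\big).
\end{equation}
Off-diagonal operators have zero trace. So $\Nn_\omega=\sum_{j\ge2}(2j)^{-1}\Rea\tau X^{2j}$ when $\|\Delta\|_\infty<\omega$. Put
\[
Q=2T\sum_\omega Q_\omega,\qquad \Nn=2T\sum_\omega\Nn_\omega,\qquad P(\Delta)=2T\sum_\omega\Rea\tau K^2 .
\]
By \eqref{eq:KSS}, $\Nn$ is finite for every periodic $\Delta$, $P$ comes from a four-linear form bounded on $L^4$, and
\begin{equation}\label{eq:taylor}
|\Nn(\Delta)-\tfrac12P(\Delta)|\le C\|\Delta\|_\infty^2\|\Delta\|_4^4\qquad\text{if }\|\Delta\|_\infty\le T .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
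By Proposition~\ref{prop:quad} below, $Q(\Delta)=\sum_n\lambda_n\|\Pi_n\Delta\|_2^2$ and $\lambda_0\to\lambda(T)$. We set $\theta_k(T)=\lambda_0$ and
\[
\F_0(\Delta)=Q(\Delta)-\lambda_0\|\Delta\|_2^2+\Nn(\Delta),
\]
so that $\F=\F_0-\delta\|\Delta\|_2^2$. Write $m(t)=\min(|t|^4,|t|^2)$. Theorem~\ref{thm:global} below provides $T_*$ and $\eta$ such that
\begin{equation}\label{eq:coer}
\F_0(\Delta)\ge c\big(\|\Delta-\Pi_0\Delta\|_2^2+\langle m(\Pi_0\Delta)\rangle\big)\qquad\text{if }\|\Delta\|_\infty\le2\eta .
\end{equation}
This proves (i) for $\delta\le0$. For $\delta>0$, small multiples of $f_\triangle$ have negative energy.

By Theorem~\ref{thm:quartic} below, $P(u)=P_\infty(u)+o(1)\|u\|_4^4$ on the lowest band. Here $P_\infty(u)\ge\gamma\|u\|_2^4$, with equality for $f_\triangle$, and $\gamma=\gamma(T)$ is bounded above and below on $I$. With \eqref{eq:taylor}, this gives the second equality in (ii).

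Suppose now that $\Delta\in\mathcal A$ and $\F(\Delta)\le0$, and put $f=\Pi_0\Delta$. We have $\|f\|_2^2\le\langle m(f)\rangle^{1/2}+\langle m(f)\rangle$. So for small $\delta$, \eqref{eq:coer} implies
\begin{equation}\label{eq:apriori}
\|\Delta-f\|_2^2+\langle m(f)\rangle\le C\delta^2 .
\end{equation}
As the cell is arbitrary, $f$ may still be large on a sparse set, which we now remove. Let $\epsilon_0=1/J$ and $\epsilon_{j+1}=\epsilon_j^3$, where the integer $J$ tends to infinity so slowly that $\delta\le\epsilon_J^3$. By \eqref{eq:apriori}, one of $\epsilon=\epsilon_0,\dots,\epsilon_{J-1}$ satisfies $\langle|f|^41_{\{\epsilon^3<|f|\le\epsilon\}}\rangle\le C\delta^2/J$. Define
\[
a=\Pi_0(f1_{\{|f|\le\epsilon^3\}}),\quad b=\Pi_0(f1_{\{\epsilon^3<|f|\le\epsilon\}}),\quad u=a+b,\quad d=\Delta-u .
\]
Since $d=\Delta-f+\Pi_0(f1_{\{|f|>\epsilon\}})$, we have
\begin{gather*}
\|a\|_\infty\le2\epsilon^3,\qquad\|b\|_\infty\le2\epsilon,\qquad\|a\|_4^4\le C\delta^2,\\
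\|b\|_4^4\le C\delta^2/J,\qquad\|d\|_2^2\le C\delta^2\epsilon^{-2}=o(\delta).
\end{gather*}
The quadratic part of $\F_0$ does not change when $a$ is subtracted from $\Delta$. Hence Lemma~\ref{lem:split} below gives
\[
\F_0(\Delta)=\F_0(\Delta-a)+\Nn(u)-\Nn(b)+O(\epsilon\delta^2).
\]
The first term on the right is nonnegative by \eqref{eq:coer}. By \eqref{eq:taylor} and Theorem~\ref{thm:quartic}, $\Nn(b)=o(\delta^2)$ and $\Nn(u)=\frac12P_\infty(u)+o(\delta^2)$. Also $\|\Delta\|_2^2=\|u\|_2^2+o(\delta)$. Therefore
\begin{equation}\label{eq:final}
\F(\Delta)+\frac{\delta^2}{2\gamma}\ge\frac12\big(P_\infty(u)-\gamma\|u\|_2^4\big)+\frac\gamma2\Big(\|u\|_2^2-\frac\delta\gamma\Big)^2-o(\delta^2).
\end{equation}
This completes the proof of (ii). In the situation of (iii), both nonnegative terms in \eqref{eq:final} are $o(\delta^2)$, and the last assertion of Theorem~\ref{thm:quartic} applies to $u$.
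\end{proof}

\begin{lemma}\label{lem:split}
If $a,b,d$ are periodic and $\|a\|_\infty+\|b\|_\infty\le T$, then
\begin{multline*}
|\Nn(a+b+d)-\Nn(b+d)-\Nn(a+b)+\Nn(b)|\\
\le C\|a\|_\infty\|d\|_2\big(\|d\|_2+\|a\|_4^2+\|b\|_4^2\big).
\end{multline*}
\end{lemma}

\begin{proof}
For $0\le s\le1$ put $e=b+sa$. Let $R$ and $R'$ be the resolvents of $H_e$ and $H_{e+d}$ at $i\omega$. By \eqref{eq:der} it suffices to estimate $\tau({\bf a}(R'-R+\G{\bf d}\G))$, where
\[
R'-R=-R{\bf d}R+R{\bf d}R'{\bf d}R .
\]
Since $\|{\bf e}\G\|,\|\G{\bf e}\|\le1/2$ and $\|R'\|\le1/\omega$, \eqref{eq:KSS} gives
\[
|\tau({\bf a}R{\bf d}R'{\bf d}R)|\le C\omega^{-2}\|a\|_\infty\|d\|_2^2 .
\]
In $\tau({\bf a}(\G{\bf d}\G-R{\bf d}R))$ we expand $R$ in powers of ${\bf e}\G$. The terms of degree zero cancel, and those of degree one are off-diagonal. The others add up to at most
\[
C\|{\bf a}\G\|\,\|{\bf d}\G\|_2\|{\bf e}\G\|_4^2\le C\omega^{-3}\|a\|_\infty\|d\|_2\|e\|_4^2 .
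\]
Both bounds are summable in $\omega$.
\end{proof}

\section{Estimates for the lowest Landau band}\label{sec:3}
We first compare $G$ with the free resolvent multiplied by a magnetic phase, a device used in \cite{G,FHL}. Let $g^0_\omega$ be the convolution kernel of $(\frac1{2k}(-\nabla^2-k^2)-i\omega)^{-1}$, and let $G^0$ be the operator with kernel $g^0_\omega$ in the sense of Section~\ref{sec:2}. Put $\mu_\omega=\omega^{-3}+k^{-1}\omega^{-2}$.

\begin{lemma}\label{lem:green}
With a universal constant,
\begin{equation}\label{eq:moment}
\nu^{-1}\int|y|^2|g_\omega(y)|^2\,dy\le C\mu_\omega .
\end{equation}
For $\omega$ in a compact subset of $(0,\infty)$ and $k$ large, we also have
\[
\|G^0\|\le C,\qquad|g_\omega^0(y)|^2\le\nu\frac{e^{-\omega|y|}}{|y|},\qquad\nu^{-1}\|g_\omega-g_\omega^0\|_{L^2}^2\le Ck^{-2},
\]
and $\nu^{-1}|g_\omega(y)|^2\to e^{-2\omega|y|}/|y|$ in $L^1(\R^2)$, uniformly in $\omega$.
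\end{lemma}

\begin{proof}
Let $p_1,p_2$ be the components of $p_{{\bf F}/2}$. The commutator $[G,x_j]=ik^{-1}Gp_jG$ has kernel $y_jg_\omega$. By the Cauchy-Schwarz inequality, $\|Gp_jG\|_2^2\le\tau(|G|^2p_j^2|G|^2)$. So the left side of \eqref{eq:moment} is at most
\[
\frac1{2k}\sum_n\frac{1+2\xi_n/k}{(\xi_n^2+\omega^2)^2}\le C\mu_\omega .
\]
Next, $g^0_\omega(y)=\frac{ik}2H_0^{(1)}(\kappa|y|)$, with $\kappa=(k^2+2ik\omega)^{1/2}=k+i\omega+O(k^{-1})$. For $\Ima z\ge0$ the Hankel function satisfies $|H_0^{(1)}(z)|^2\le2(\pi|z|)^{-1}e^{-2\Ima z}$, and the ratio of the two sides tends to $1$ as $z\to\infty$ in the first quadrant. This gives the pointwise bound, and the $L^1$ limit for $g^0_\omega$.

On radial functions $p_{{\bf F}/2}^2=-\nabla^2+|x|^2/16$. Hence $(h-i\omega)G^0=1+D$, where $D$ has kernel $|y|^2g^0_\omega/32k$. The pointwise bound gives $\|D\|\le Ck^{-1/2}$ and $\|D\|_2\le Ck^{-1}$. The remaining statements follow from $G^0-G=GD$.
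\end{proof}

\begin{proposition}\label{prop:quad}
We have $Q_\omega(\Delta)=\sum_n\lambda_{n,\omega}\|\Pi_n\Delta\|_2^2$, with $0\le\lambda_{n,\omega}\le C_n\mu_\omega$ and $C_n$ depending only on $n$. Put $\lambda_n=2T\sum_\omega\lambda_{n,\omega}$. Then $\lambda_0\to\lambda(T)$ uniformly on $I$, and for $k\ge k_0$,
\begin{equation}\label{eq:gap}
\inf_{n\ge1}\lambda_n\ge\lambda_0+c .
\end{equation}
If $I\subset[1,\infty)$, then for $k\ge k_0$, with universal constants $c_*,C_*$,
\begin{equation}\label{eq:high}
\lambda_0\le C_*T^{-2},\qquad\lambda_n\ge c_*T^{-2}\min(n,T^2).
\end{equation}
\end{proposition}

\begin{proof}
Writing out the kernels gives $\tau K=\nu^{-1}\int|g_\omega(y)|^2\langle\bar\Delta\,S_y\Delta\rangle\,dy$. By \eqref{eq:landau},
\[
\lambda_{n,\omega}=\nu^{-1}\int|g_\omega|^2(1-\ell_n)\,dy .
\]
Since $0\le1-\ell_n(y)\le C_n|y|^2$, the first bound follows from \eqref{eq:moment}. For $k\ge T$ it implies the first part of \eqref{eq:high}. Since $|\ell_n|\le1$, Lemma~\ref{lem:green} gives, \emph{uniformly in $n$},
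\[
\lambda_{n,\omega}\to\lambda^\infty_{n,\omega}=2\pi\int_0^\infty e^{-2\omega r}(1-\ell_n(r))\,dr .
\]
The tail of $\sum_\omega\mu_\omega$ is small uniformly in $k$, and
\begin{equation}\label{eq:sinh}
2T\sum_\omega e^{-2\omega r}=\frac T{\sinh(2\pi Tr)} .
\end{equation}
Thus $\lambda_0\to\lambda(T)$.

We insert $r^{-1}e^{-2\omega r}=\int_0^\infty(\pi s)^{-1/2}e^{-sr^2-\omega^2/s}\,ds$ and use the Laplace transform of $L_n$. This gives
\[
\lambda^\infty_{n,\omega}-\lambda^\infty_{0,\omega}=\int_0^\infty\frac{4\sqrt\pi\,e^{-\omega^2/s}}{\sqrt s\,(4s+1)}\Big[1-\Big(\frac{4s-1}{4s+1}\Big)^n\Big]ds .
\]
For each $\omega$ this is bounded below by a positive number independent of $n\ge1$. To get \eqref{eq:gap}, keep a large finite number of the nonnegative terms of $\lambda_n$, and use again the bound on the tail of $\lambda_0$. For $\omega\ge1$, the interval $\omega^2\le s\le2\omega^2$ contributes at least $c\,\omega^{-1}\min(1,n/\omega^2)$, with $c$ universal. Taking $\omega=\pi T$ gives the second part of \eqref{eq:high}.
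\end{proof}

We turn to the quartic term. Let $\Gamma^\circ=\{w:w\wedge y\in2\pi\mathbb Z\text{ for all }y\in\Gamma\}$. For $f$ periodic and in the lowest band, define
\[
A(w)=|\langle\bar f\,U_wf\rangle|^2\quad(w\in\Gamma^\circ),\qquad P_\infty(f)=\sum_{w\in\Gamma^\circ}A(w)V_T(w).
\]
Note that $A(w)\le A(0)=\|f\|_2^4$. For $f_\triangle$ we have $\Gamma^\circ=\Lambda$ and $A\equiv1$.

For a unit vector $v$ write $f_t=S_{tv}f$. By \eqref{eq:weyl} and \eqref{eq:landau}, for $w\in\Gamma^\circ$,
\begin{equation}\label{eq:two}
\begin{split}
\langle e^{ix\wedge w}f_t\bar f_{t'}\rangle&=\langle\bar f\,S_{-t'v}S_wS_{tv}U_{-w}f\rangle\\
&=\langle\bar f\,U_{-w}f\rangle\,e^{\frac i2(t+t')w\wedge v-\frac14|w+(t-t')v|^2}.
\end{split}
\end{equation}
Parseval's formula then gives
\begin{multline}\label{eq:four}
\langle f_{t_1}\bar f_{t_2}f_{t_3}\bar f_{t_4}\rangle=\sum_wA(w)\exp\Big(\tfrac i2(t_1+t_2-t_3-t_4)\,w\wedge v\\
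-\tfrac14|w+(t_1-t_2)v|^2-\tfrac14|w-(t_3-t_4)v|^2\Big).
\end{multline}
In particular $\|f\|_4^4=\sum_wA(w)e^{-|w|^2/2}$.

\begin{theorem}\label{thm:quartic}
As $k\to\infty$, uniformly for $T\in I$ and periodic $f$ in the lowest band,
\begin{equation}\label{eq:Plimit}
P(f)=P_\infty(f)+o(1)\|f\|_4^4 .
\end{equation}
Moreover $P_\infty(f)\ge c\|f\|_4^4$ and $P_\infty(f)\ge\gamma(T)\|f\|_2^4$, with equality in the latter for $f_\triangle$. If $\|f\|_2=1$ and $P_\infty(f)-\gamma(T)\to0$ along a sequence, then the radial diffraction pattern of $f$ converges as in Theorem~\ref{thm:main}{\rm(iii)}.
\end{theorem}

\begin{proof}
Since $|\tau K^2|\le C\omega^{-3}\|f\|_4^4$, we may pass to the limit for one $\omega$ at a time.

Let $\zeta$ be a smooth radial cutoff, $0\le\zeta\le1$, equal to $1$ on the unit disc, and let $\zeta_L=\zeta(\cdot/L)$. The operator with kernel $\zeta_Lg^0_\omega$ is an average of the operators $e^{iq\cdot x}G^0e^{-iq\cdot x}$ against the Fourier transform of $\zeta_L$. So it is bounded uniformly in $k$ and $L$. By Lemma~\ref{lem:green}, \eqref{eq:KSS0} with $p=4$, and H\"older's inequality, substituting it for $G$ changes $\tau K^2$ by at most $C(k^{-2}+e^{-cL})^{1/4}\|f\|_4^4$.

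After the substitution, the trace equals
\begin{equation}\label{eq:trace}
\nu^{-1}\int g^0_\omega(y_1)\bar g^0_\omega(y_2)g^0_\omega(y_3)\bar g^0_\omega(y_4)\,W_L(y_1,y_2,y_3)\,dy_1dy_2dy_3 .
\end{equation}
Here $y_4=-y_1-y_2-y_3$ and, with $z_j=y_1+\dots+y_j$,
\[
W_L=e^{\frac i4(z_2\wedge z_3-z_1\wedge z_2)}\,\big\langle S_{z_1}f\;\overline{S_{z_2}f}\;S_{z_3}f\;\bar f\big\rangle\prod_{j=1}^4\zeta_L(y_j).
\]
The operator $S_z\Pi_0$ is an integral of the $S_y$ against a Schwartz function depending smoothly on $z$. Thus $W_L$ is smooth and compactly supported, and
\[
W_L=\int\widehat W_L(q)e^{i\sum_{j\le3}q_j\cdot y_j}\,dq,\qquad|\widehat W_L(q)|\le C_L(1+|q|)^{-7}\|f\|_4^4 .
\]
Put $q_4=0$ and $\xi(p)=(|p|^2-k^2)/2k$. Then \eqref{eq:trace} is $\int\widehat W_L(q)J_k(q)\,dq$, where
\[
J_k(q)=\int\prod_{j=1}^4\big(\xi(p+q_j)+(-1)^ji\omega\big)^{-1}\frac{dp}{(2\pi)^2\nu}.
\]
In the variables $\xi=\xi(p)$ and $v=p/|p|$, the measure is $d\xi\,dv/2\pi$, where $dv$ is arc length. By H\"older's inequality, $J_k$ is uniformly bounded, and large $|\xi|$ contribute uniformly little. For bounded $\xi$ and $q$ we have $\xi(p+q_j)\to\xi+v\cdot q_j$. So $J_k$ converges locally uniformly. In its limit we insert
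\[
(\xi\mp i\omega)^{-1}=\pm i\int_0^\infty e^{\mp is\xi-\omega s}\,ds
\]
in each of the four factors, with variables $s_1,\dots,s_4$. The integral in $\xi$ gives a factor $2\pi$ and imposes $s_1+s_3=s_2+s_4=:r$. After $v\mapsto-v$, the function $W_L$ is evaluated at the collinear points $y_j=(-1)^{j+1}s_jv$, where its phase factor is $1$.

Write $s_{1},s_3=r(1\pm\alpha)/2$ and $s_{2},s_4=r(1\pm\beta)/2$, with $\alpha,\beta\in[-1,1]$. Letting $k\to\infty$ and then $L\to\infty$, we obtain
\[
\tau K^2=\int e^{-2\omega r}\langle f_{s_1}\bar f_0\,f_{s_4}\bar f_{s_1-s_2}\rangle\,\frac{r^2}4\,dr\,dv\,d\alpha\,d\beta+o(1)\|f\|_4^4 .
\]
By \eqref{eq:four}, with $y=rv$, the mean value in this integral equals
\[
\sum_wA(w)\exp\Big(-\frac{|w|^2}2-\frac{1+\alpha^2}8|y|^2-\frac\alpha2\,w\cdot y+\frac{i\beta}2\,w\wedge y\Big).
\]
We sum over $\omega$ by \eqref{eq:sinh} and use Euler's product,
\[
\frac{2\pi Tr}{\sinh(2\pi Tr)}=\prod_{j\ge1}\Big(1+\frac{4T^2r^2}{j^2}\Big)^{-1}=\mathbb E\,e^{-Zr^2/8}.
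\]
The measure in $r$ and $v$ becomes $(8\pi)^{-1}\mathbb E\,e^{-Z|y|^2/8}\,dy$. With $\varkappa=1+\alpha^2+Z$, the integral in $y$ is Gaussian:
\[
\frac1{8\pi}\int_{\R^2}e^{-\frac\varkappa8|y|^2-\frac\alpha2w\cdot y+\frac{i\beta}2w\wedge y}\,dy=\frac1\varkappa\exp\Big(\frac{(\alpha^2-\beta^2)|w|^2}{2\varkappa}\Big).
\]
All sums and integrals converge absolutely, since $\alpha^2/\varkappa\le1/2$. The result is \eqref{eq:V}, and \eqref{eq:Plimit} is proved.

By \eqref{eq:V}, $V_T(w)=\int e^{-a|w|^2/2}\,d\sigma_T(a)$ for a finite positive measure $\sigma_T$ on $[\frac12,2]$. Choose $z_0$ such that $Z\le z_0$ with probability at least $1/2$ for all $T\in I$. For $Z\le z_0$ and $\frac12\le\alpha\le1$, the map $\beta\mapsto(1+\beta^2+Z)/\varkappa$ is $2$-Lipschitz on $[0,1]$. Its range contains $[a_0,1]$, where $a_0=1-1/(4z_0+8)$. Therefore
\begin{equation}\label{eq:sigma}
d\sigma_T\ge c\,da\quad\text{on }[a_0,1].
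\end{equation}
This gives $P_\infty(f)\ge c\|f\|_4^4$. The bound $P_\infty(f)\ge\gamma(T)\|f\|_2^4$ follows by integrating Proposition~\ref{prop:LP} below against $\sigma_T$.

For the last assertion, put
\[
\Theta_f(a)=\sum_wA(w)e^{-a|w|^2/2},\qquad\Theta(a)=\sum_{w\in\Lambda}e^{-a|w|^2/2}.
\]
By Proposition~\ref{prop:LP} and \eqref{eq:sigma}, $\Theta_f\to\Theta$ in $L^1(a_0,1)$. These functions decrease on the real axis, so they are locally uniformly bounded and holomorphic on $\Rea a>a_0$. By Vitali's theorem they converge there. The continuity theorem for Laplace transforms shows that the distribution of $|w|$ under the weights $A(w)e^{-|w|^2/2}$ converges weakly to the one for $f_\triangle$. By \eqref{eq:two}, these weights are the squared moduli of the Fourier coefficients of $|f|^2$.
\end{proof}

For a Schwartz function $\varphi$, put $\tilde\varphi(w)=(2\pi)^{-1}\int\varphi(y)e^{iy\wedge w}\,dy$. We use the following result \cite[Theorem~1.2]{OAI}, rescaled to covolume $2\pi$.

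\smallskip\noindent
\emph{For every $a>0$ there is a real radial Schwartz function $\varphi$ with $\varphi(w)\le e^{-a|w|^2/2}$ and $\tilde\varphi(w)\ge0$ on $\R^2$, and with equality in both on $\Lambda\setminus\{0\}$.}
\smallskip

The next proposition is the linear programming bound of \cite{CK} in the lowest band. For $a=1$ it is due to \cite{DS,Ch}, and their argument works for every $a$.

\begin{proposition}\label{prop:LP}
For every $a>0$ and every periodic $f$ in the lowest band,
\[
\sum_{w\in\Gamma^\circ}A(w)e^{-a|w|^2/2}\ge\|f\|_2^4\sum_{w\in\Lambda}e^{-a|w|^2/2}.
\]
\end{proposition}

\begin{proof}
Evaluate $\langle|S_yf|^2|f|^2\rangle$ by \eqref{eq:four}, with the two possible pairings. This gives
\[
\sum_wA(w)e^{-|w+y|^2/2}=\sum_wA(w)e^{iw\wedge y-|w|^2/2}.
\]
In other words, $\sum A\varphi=\sum A\tilde\varphi$ when $\varphi$ is a translate of $e^{-|w|^2/2}$. These translates span a dense subspace of the Schwartz space, so the identity holds for all Schwartz functions. With $\varphi$ as in the quoted result,
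\[
\sum_{w\ne0}A(w)e^{-a|w|^2/2}\ge\sum_wA(w)\tilde\varphi(w)-A(0)\varphi(0)\ge A(0)\big(\tilde\varphi(0)-\varphi(0)\big).
\]
For $f_\triangle$ both inequalities are equalities, which identifies the constant.
\end{proof}

\section{Estimates for the global problem}
It remains to prove \eqref{eq:coer}. In this section $m(t)=\min(|t|^4,|t|^2)$ as before, and $\Delta^\perp=\Delta-\Pi_0\Delta$.

\begin{theorem}\label{thm:global}
There is a universal $T_*$ such that, for every compact interval $I\subset(0,\infty)$, there exist $c,k_0,\eta>0$ for which
\begin{equation}\label{eq:coer2}
\F_0(\Delta)\ge c\big(\|\Delta^\perp\|_2^2+\langle m(\Pi_0\Delta)\rangle\big)
\end{equation}
holds for $T\in I$ and $k\ge k_0$ in each of the following cases.

{\rm(i)} $\Delta$ is periodic and $\|\Delta\|_\infty\le2\eta$.

{\rm(ii)} $I\subset[T_*,\infty)$ and $\Delta$ is any periodic function.
\end{theorem}

Part (ii) cannot be obtained from the power series. Our starting point is the following consequence of the convexity of $\phi$. We write $X_1=X_1[\Delta]=X+X^*$ and $X_2=X^*X$.

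\begin{lemma}\label{lem:convex}
There is a universal $C_0$ such that, for every bounded self-adjoint off-diagonal $Y$ with $\|Y\|_2<\infty$,
\[
2E_\omega(\Delta)\ge\tau(YX_1)-\tfrac12\tau Y^2-C_0\,\tau m(Y)+\tfrac1{16}\tau m(|X|).
\]
\end{lemma}

\begin{proof}
The Legendre transform of $\phi$ is $\phi^*(t)=-t-\log(1-t)$. For $|t|\le\frac12$ it is at most $\frac12t^2+\frac13t^3+t^4$.

Let $Y_1$ be the truncation of $Y$ at $\pm\frac14$. It is off-diagonal, being an odd function of $Y$. Let $Y_2=\frac14\min(X_2,1)$, which is block diagonal. The trace inequality of Klein, applied to $\phi(s)+\phi^*(t)\ge st$, gives
\[
2E_\omega\ge\tau(Y_1X_1)+\tau(Y_2X_2)-\tau\phi^*(Y_1+Y_2).
\]
Terms of odd degree in $Y_1$ have zero trace. Using $2\tau(Y_1^2Y_2)\le\tau Y_1^4+\tau Y_2^2$ and $\tau(Y_1+Y_2)^4\le8\tau Y_1^4+8\tau Y_2^4$, we find
\[
\tau\phi^*(Y_1+Y_2)\le\tfrac12\tau Y_1^2+9\tau Y_1^4+2\tau Y_2^2 .
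\]
Moreover $\tau(Y_2X_2)-2\tau Y_2^2\ge\frac18\tau m(|X|)$, $\tau Y_1^2\le\tau Y^2$ and $\tau Y_1^4\le\tau m(Y)$.

It remains to estimate $\tau(Y'X_1)$, where $Y'=Y-Y_1$. We have $\tau|Y'|^2+\tau|Y'|^{4/3}\le C\tau m(Y)$. Split $X$ by the spectral projections of $|X|$ below and above $1$. Apply H\"older's and Young's inequalities, with exponents $(4,\frac43)$ for the first part and $(2,2)$ for the second. This gives $|\tau(Y'X_1)|\le\frac1{16}\tau m(|X|)+C\tau m(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
(i) Let $f=\Pi_0\Delta$. By Theorem~\ref{thm:quartic}, $P(f)\ge c\|f\|_4^4$ for large $k$. Since $P$ comes from a bounded form on $L^4$, Young's inequality and \eqref{eq:taylor} give, for small $\eta$,
\[
\Nn(\Delta)\ge c\|f\|_4^4-C\|\Delta^\perp\|_4^4\ge c\|f\|_4^4-C\eta^2\|\Delta^\perp\|_2^2 .
\]
The last term is absorbed by the gap \eqref{eq:gap}.

(ii) Assume $k\ge T\ge1$. Fix an integer $N$, to be chosen below. Until the last paragraph, constants are universal or, when indicated, depend only on $N$. Put
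\[
\Pi=\sum_{n\le N}\Pi_n,\qquad\varphi=\Pi\Delta,\qquad\mathcal U=\big\langle\min(|\varphi|^4,T^2|\varphi|^2)\big\rangle .
\]
We use Lemma~\ref{lem:convex} with $Y=X_1[\varphi]+sX_1[\Delta-\varphi]$, where $s>0$. Since $\tau X_1^2=4Q_\omega$ is diagonal in the Landau bands,
\[
\tau(YX_1)-\tfrac12\tau Y^2=2Q_\omega(\varphi)+(4s-2s^2)Q_\omega(\Delta-\varphi).
\]

To bound $\tau m(Y)$, consider the map $\mathcal L:u\mapsto X_1[\Pi u]$, whose upper right block is complex linear. By Proposition~\ref{prop:quad}, $\|\mathcal Lu\|_2^2\le C_N\mu_\omega\|u\|_2^2$. Also $\|\mathcal Lu\|\le C_N\omega^{-1}\|u\|_\infty$. By interpolation,
\[
\|\mathcal Lu\|_4^4\le C_N\mu_\omega\omega^{-2}\|u\|_4^4 .
\]
For self-adjoint $Y',Y''$ we have
\[
\tau m(Y'+Y'')\le32\big(\|Y'\|_4^4+\|Y''\|_2^2\big).
\]
This follows from $m(t'+t'')\le16(t'^4+t''^2)$ and the inequality ${\sf s}_{2t}(Y'+Y'')\le{\sf s}_t(Y')+{\sf s}_t(Y'')$ for generalized singular numbers \cite{FK}. Take $Y'=\mathcal L(\varphi1_{\{|\varphi|\le T\}})$ and $Y''=Y-Y'$. By the orthogonality of the bands, and since $\omega\ge T$,
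\[
\tau m(Y)\le C_N\mu_\omega T^{-2}\mathcal U+128s^2Q_\omega(\Delta-\varphi).
\]
Fix $s=1/(1+64C_0)$. Lemma~\ref{lem:convex} now gives
\[
E_\omega(\Delta)\ge Q_\omega(\varphi)+sQ_\omega(\Delta-\varphi)-C_N\mu_\omega T^{-2}\mathcal U+\tfrac1{32}\tau m(|X|).
\]
We sum over $\omega$, using $T\sum_\omega\mu_\omega\le CT^{-2}$. We keep the last term only for $\omega=\pi T$, and estimate it by Lemma~\ref{lem:density} below. The result is
\[
2T\sum_\omega E_\omega(\Delta)\ge Q(\varphi)+sQ(\Delta-\varphi)+(c_NT^{-2}-C_NT^{-4})\,\mathcal U .
\]

Choose $N$ such that $sc_*N\ge2C_*$, and then $T_*$ such that $T_*^2\ge\max(N,2C_N/c_N)$. Let $I\subset[T_*,\infty)$ and $k\ge k_0$. By \eqref{eq:high}, $s\lambda_n-\lambda_0\ge C_*T^{-2}$ for $n>N$. For $1\le n\le N$ we use \eqref{eq:gap}. Hence $\F_0(\Delta)\ge c(\|\Delta^\perp\|_2^2+\mathcal U)$, with $c$ depending on $I$. Finally,
\[
\langle m(\Pi_0\Delta)\rangle\le C\big(\mathcal U+\|\varphi-\Pi_0\Delta\|_2^2\big)\le C\big(\mathcal U+\|\Delta^\perp\|_2^2\big),
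\]
and \eqref{eq:coer2} follows.
\end{proof}

\begin{lemma}\label{lem:density}
If $k\ge T\ge1$ and $\omega=\pi T$, then $\tau m(|X|)\ge c_NT^{-3}\mathcal U$.
\end{lemma}

\begin{proof}
The operator $GG^*=(h^2+\omega^2)^{-1}$ has kernel $\omega^{-1}\Ima g_\omega$. Write
\[
\nu^{-1}\omega^{-2}(\Ima g_\omega)^2=Mj,
\]
with $j$ a probability density. Then $M=(2k)^{-1}\sum_n(\xi_n^2+\omega^2)^{-2}\ge c\,\omega^{-3}$. By \eqref{eq:moment}, $\int|y|^2j\le C$.

Put $\varrho=j*|\Delta|^2$, $\varrho'=\min(\varrho,\omega^2)$ and $Y=\frac12\G^*\varrho'\G$, so that $0\le Y\le1$. We have $\min(s^2,s)\ge st-t^2$ for $s\ge0$ and $0\le t\le1$. Klein's inequality gives
\[
\tau m(|X|)\ge\tau(YX_2)-\tau Y^2=M\langle\varrho'\varrho\rangle-\tfrac M2\langle\varrho'\,(j*\varrho')\rangle\ge\tfrac M2\langle\min(\varrho^2,\omega^2\varrho)\rangle .
\]
The moment bound on $j$ implies $e^{-|\cdot|}*j\ge c\,e^{-|\cdot|}$. Since the kernel of $\Pi$ has Gaussian decay,
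\[
|\varphi|^2\le C_N\,e^{-|\cdot|}*|\Delta|^2\le C_N'\,e^{-|\cdot|}*\varrho .
\]
The function $\min(t^2,T^2t)$ lies within a factor $2$ of the convex function $t^2/(1+t/T^2)$. So Jensen's inequality gives $\mathcal U\le C_N\langle\min(\varrho^2,T^2\varrho)\rangle$, and the lemma follows.
\end{proof}

\end{document}
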